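\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The chemical distance at the KPZ scale]{Moderate deviations of the chemical distance at the Kardar--Parisi--Zhang scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the chemical distance between two points at distance $n$ in supercritical Bernoulli percolation on $\Zd$, $d\ge2$. In every direction of curvature of the limit shape outside the percolation cone, we show that it differs from its deterministic equivalent by at most $n^{1/3}$, and that geodesics wander by at most $n^{2/3}$, up to logarithmic factors. We also bound both tails of the moderate deviations. In the plane, all these upper bounds have the exponents predicted by the Kardar--Parisi--Zhang theory. An excess $t$ has probability $\exp(-t^{1+o(1)})$ from $t=n^{1/2+o(1)}$ on in these directions, and from $t=n^{d/(2d-1)}$ on in every direction. The main tool is a coupling that translates the territory of one of two competing growths.
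\end{abstract}

\maketitle

\section{Introduction and results}

Fix $d\ge2$ and $p\in(p_c(\Zd),1)$, and declare each edge of $\Zd$ open with probability $p$, independently of the others. The chemical distance $D(x,y)$ is the least number of edges in an open path joining $x$ to $y$; it is infinite if there is no such path. Let $x^*$ be the point of the infinite cluster $C_\infty$ nearest to $x$, with ties broken by a translation-invariant rule, and put $D^*(x,y)=D(x^*,y^*)$. We write $|\cdot|$ for the $\ell^1$ norm and $[x]$ for a lattice point nearest to $x\in\Rd$.

On large scales, $D$ is described by a deterministic norm $\mu$~\cite{GM04}. Garet and Marchand~\cite{GM} proved that, for $|y|=n$, the error $D(0,y)-\mu(y)$ is at most of order $\sqrt n\log n$, and that a deviation of size $t\in[C\sqrt n\log n,n]$ has probability at most $C\exp(-ct/\sqrt n)$. These bounds are not expected to be sharp. In the plane, the Kardar--Parisi--Zhang (KPZ) theory~\cite{KPZ} predicts an error of order $n^{1/3}$, geodesics that wander by $n^{2/3}$, a lower tail $\exp(-c(t^3/n)^{1/2})$ and an upper tail $\exp(-ct^3/n)$. In higher dimensions the fluctuations should be smaller still. We prove upper bounds of this form in every dimension.

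Let $\K=\{\theta\in\Rd:\ \theta\cdot x\le\mu(x)\text{ for all }x\}$ be the polar of the limit shape $\{\mu\le1\}$. If $\mu(v)=1$, a \emph{normal at $v$} is a point $\theta\in\K$ with $\theta\cdot v=1$. We call $v$ a \emph{direction of curvature} if $\K$ contains a Euclidean ball passing through some normal at $v$. This is the dual form of the condition of Newman and Piza~\cite{NP}. By Alexandrov's theorem (see~\cite{Sch}), such a ball exists at almost every point of $\partial\K$. Thus almost every normal belongs to a direction of curvature.

\begin{theorem}\label{thD}
Let $v$ be a direction of curvature. There is a constant $C$ such that, for $n\ge C$, $y=[nv]$ and $t\in[n^{1/3}\log^Cn,\,n]$,
\begin{equation}\label{lowD}
\P\big(D(0,y)\le\mu(y)-t\big)\le\exp\Big(-\frac{(t^3/n)^{1/2}}{\log^Cn}\Big).
\end{equation}
If moreover $\mu(v)>|v|$, then
\begin{gather}
\P\big(\mu(y)+t\le D(0,y)<\infty\big)\le\exp\Big(-\frac{\min\{(t^3/n)^{d/2},\,t\}}{\log^Cn}\Big),\label{upD}\\
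\E\big[(D^*(0,y)-\mu(y))^2\big]\le n^{2/3}\log^Cn,\label{varD}
\end{gather}
and, with probability at least $1-1/n$, every geodesic from $0^*$ to $y^*$ stays within distance $n^{2/3}\log^Cn$ of the segment $[0,y]$.
\end{theorem}

The second result needs no assumption on the direction.

\begin{theorem}\label{thall}
There is a constant $C$ such that, for every $y\in\Zd$ with $n=\mu(y)\ge C$ and every $t\in[n^{1/2}\log^Cn,\,n]$,
\begin{equation}\label{allD}
e^{-Ct}\le\P\big(\mu(y)+t\le D(0,y)<\infty\big)\le\exp\Big(-\frac{\min\{(t^2/n)^{d},\,t\}}{\log^Cn}\Big).
\end{equation}
\end{theorem}

The minimum in~\eqref{upD} equals $t$ as soon as $t\ge n^{d/(3d-2)}$, and in particular for $t\ge\sqrt n$. Together with the lower bound in~\eqref{allD}, this identifies the speed of the upper deviations, up to logarithms, on the whole range considered in~\cite{GM}. In an arbitrary direction the speed is identified for $t\ge n^{d/(2d-1)}$.

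The condition $\mu(v)>|v|$ says that $v$ lies outside the percolation cone $\{\mu=|\cdot|\}$. It always holds when $p$ is below the critical parameter $\vec p_c$ of oriented percolation~\cite{vdBK}. In the plane it holds for almost every normal whenever $p\ne\vec p_c$ (Remark~\ref{plane}). In the remaining cases it holds for a set of normals of positive measure, unless the limit shape is the convex hull of its points in the cone; we do not exclude that possibility. We also do not prove that every direction is a direction of curvature, nor any lower bound other than the one in~\eqref{allD}.

Most of the work is done on a truncated distance. Given $n$, put $M=\lceil\log^2n\rceil$, give weight $1$ to open edges and weight $M$ to closed edges, and let $T$ be the resulting passage time. Thus $T\le D$. Given $v$ and a normal $\theta$ at $v$, set
\[
\hT(x,y)=T(x,y)-\theta\cdot(y-x),\qquad m(x)=\mu(x)-\theta\cdot x\ge0 .
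\]

\begin{theorem}\label{thT}
Let $\chi=1/2$, or let $\chi=1/3$ and assume that $\K$ contains a ball through $\theta$. There is a constant $C$ such that the following holds for $n\ge C$.
\begin{enumerate}[\rm(i)]
\item For $x\in\Zd$, $0<\delta\le1/C$ and $r>0$,
\[
\P\Big(\hT(0,x)\le\tfrac12m(x)-C(\delta^{1/\chi-1}+n^{-10})|x|-r\Big)\le\exp\Big(-\frac{\delta r}{CM^2}\Big).
\]
\end{enumerate}
If $\chi=1/3$, assume from now on that $\mu(v)>|v|$.
\begin{enumerate}[\rm(i)]\setcounter{enumi}{1}
\item For $|x|\le n^2$, we have $\E[\hT(0,x)_+]\le(|x|^\chi+m(x))\log^Cn$.
\item For $t\in[n^\chi\log^Cn,\,n]$,
\[
\P\big(\hT(0,[nv])\ge t\big)\le\exp\big(-(t/n^\chi)^{d/(1-\chi)}/\log^Cn\big).
\]
\end{enumerate}
When $\chi=1/2$, the constant does not depend on $v$ or $\theta$.
\end{theorem}

The exponent $1/3$ comes from two inequalities that hold for any bounded weights.

\begin{theorem}\label{thkey}
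Let $T$ be the passage time for i.i.d.\ edge weights on $\Zd$ with values in an interval $[1,M]$. Let $\mu_T$ be its time constant and $\K_T$ the polar of its limit shape.
\begin{enumerate}[\rm(a)]
\item Let $\|\theta\|_\infty\le M$, let $\eta\ge0$, and let $S$ be a set of coordinate vectors. Let $f:\Zd\to\R\cup\{+\infty\}$ satisfy $f(z\pm k)\le f(z)+\eta$ for all $z\in\Zd$ and $k\in S$. Assume that the minima
\[
X(x)=\min_z\{T(x,z)-\theta\cdot(z-x)+f(z)\}
\]
are almost surely finite and attained. If $x-y$ is in the span of $S$, then
\begin{equation}\label{gauss}
\forall r>0\qquad\P\big(X(y)-X(x)\ge\eta|x-y|+r\big)\le\exp\Big(-\frac{r^2}{96M^2|x-y|}\Big).
\end{equation}
\item If $\theta+\zeta$ and $\theta-\zeta$ belong to $\K_T$, then for all $y\in\Zd$ and $t>0$,
\begin{equation}\label{chord}
\P\big(T(0,y)\le\theta\cdot y-t\big)\le\exp\Big(-\frac{\|\zeta\|_\infty\,t}{96M^2}\Big).
\end{equation}
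\end{enumerate}
\end{theorem}

The bound~\eqref{gauss} does not depend on the distance to the target. To use~\eqref{chord}, note that a ball contains a chord of length of order $\sqrt\eps$ at depth $\eps$. With $\eps=t/n$, the exponent in~\eqref{chord} is then of order $t^{3/2}/n^{1/2}$.

The bounds in~\cite{GM} follow the work of Kesten~\cite{Kes} and Alexander~\cite{Alex} on first-passage percolation. Benjamini, Kalai and Schramm~\cite{BKS} lowered the variance bound in that model to $n/\log n$. Dembin~\cite{Dem} obtained the same bound for the chemical distance, and Can and Nguyen~\cite{CN} the corresponding concentration. An exponent $1/2-\eps$, for some $\eps>0$, has recently been reached for rotationally invariant models by Basu, Sidoravicius and Sly~\cite{BSS} and by Armstrong and Bou-Rabee~\cite{AB}. In directions of curvature, Newman and Piza~\cite{NP} bounded the wandering exponent by $3/4$. The exponents $1/3$ and $2/3$ themselves are known for exactly solvable planar models, see~\cite{Joh,BCS}. Deviations of the chemical distance of order $n$ are studied in~\cite{GM07,DN}.

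The proof of Theorem~\ref{thT} has three steps.
\begin{itemize}
\item The lower tail follows from Theorem~\ref{thkey}. We let two growths compete and translate the edges explored by one of them by one lattice step. This is motivated by the argument of Gu and Quastel~\cite{GQ}, who derive Brownian increments for the KPZ equation from Gaussian integration by parts. Translating part of a configuration is also a classical device for the one-dimensional contact process~\cite[Chapter~VI]{Lig}.
\item To bound the expectation, we cut a long geodesic into pieces, as Burago does for periodic metrics~\cite{Bur}. We then show that a value reached with polynomially small probability cannot be far below the mean. Otherwise, pushing the change of measure further would contradict the lower tail. This uses Marton's coupling~\cite{Marton} and shortcuts in the spirit of~\cite{vdBK}, and it imitates a convexity property of Gaussian measures~\cite{Chen}.
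\item For the upper tail we average over many parallel routes. This is close to the grid argument of Ganguly and Hegde~\cite{GH}.
\end{itemize}

Section~2 compares $D$ with $T$ and deduces Theorems~\ref{thD} and~\ref{thall} from Theorem~\ref{thT}. Sections~3, 4 and~5 carry out the three steps.

\section{Some estimates}

The constants $c,C>0$ may change from line to line and never depend on $n$. We write $A\lesssim B$ for $A\le B\log^Cn$. An event has \emph{overwhelming probability} if, for every $k$, its probability is at least $1-n^{-k}$ for large $n$. For a path $\pi$ from $x$ to $y$, $\hT(\pi)$ denotes its weight minus $\theta\cdot(y-x)$.

\subsection{Classical estimates}

The following bounds are proved or recalled in~\cite{GM}. The second rests on~\cite{AP} and the last comes from~\cite{GM07}. There is $\rho\ge1$ such that
\begin{gather}
\P(0\notin C_\infty,\ 0\leftrightarrow\{|z|\ge r\})+\P(|0^*|\ge r)\le Ce^{-cr},\label{holes}\\
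\P(t<D(0,y)<\infty)+\P(D^*(0,y)>t)\le Ce^{-ct}\quad\text{for }t\ge\rho|y|,\label{AP}\\
\E|D^*(0,y)-\mu(y)|\le C\sqrt{|y|}\log(1+|y|),\label{GMmean}\\
\P(D(0,y)\le(1-\eps)\mu(y))\le C_\eps e^{-c_\eps|y|}\quad\text{for }\eps>0.\label{GMld}
\end{gather}

We also use two general results. The first is Finner's inequality~\cite{Fin}. Let each $f_i\ge0$ depend on a set $S_i$ of independent coordinates, and let the weights $w_i\ge0$ satisfy $\sum_{i:\,e\in S_i}w_i\le1$ for every coordinate $e$. Then
\begin{equation}\label{finner}
\E\prod_if_i^{w_i}\le\prod_i(\E f_i)^{w_i}.
\end{equation}
The second is the theorem of Stromquist and Woodall~\cite{SW}: given $k$ finite nonatomic measures on an interval and $\alpha\in[0,1]$, some union of at most $k$ intervals carries exactly the fraction $\alpha$ of each measure.

\subsection{Estimates for the truncated distance}

Note first that
\begin{equation}\label{ends}
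|T(0,y)-T(0^*,y^*)|\le M(|0^*|+|y^*-y|).
\end{equation}
In the next lemma, $M$ is any large integer and the constants do not depend on it.

\begin{lemma}\label{trunc}
For $|y|\ge2$ and $1\le r\le|y|$,
\[
\P\Big(D^*(0,y)-T(0^*,y^*)\ge C\big(|y|e^{-cM}+r\log|y|\big)\Big)\le Ce^{-cr}\log|y|.
\]
Consequently $(1-Ce^{-cM})\K\subset\K_T$.
\end{lemma}

\begin{proof}
We use a variant of the red edges of~\cite{GM}. Put $\Gamma=6\rho$. Add to the open graph a \emph{red} edge of length $\Gamma\ell$ between any two vertices at distance at most $\ell$, and let $D^\ell$ be the resulting metric. Then $D^\ell\le T$ if $\Gamma\ell\le M$.

Call a vertex \emph{big} if its open cluster reaches distance $\ell$ from it. Call $w$ \emph{good} if, in the ball of radius $20\ell$ around $w$, every vertex is within distance $\ell$ of a big vertex, and any two big vertices $u,u'$ satisfy $D(u,u')\le\rho\max(|u-u'|,\ell)$. This event depends only on the edges within distance $C\ell$ of $w$. By~\eqref{holes} and~\eqref{AP}, it fails with probability at most $Ce^{-c\ell}$.

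We claim that no red edge of a $D^\ell$-geodesic from $0^*$ to $y^*$ starts at a good vertex $w$. Suppose one does. Let $\sigma$ be the shortest subpath that contains this edge and has big endpoints $u,u'$. The interior vertices of $\sigma$ are not big, so each run of open edges in $\sigma$ has diameter less than $2\ell$. A subpath of $\sigma$ with $j$ red edges therefore has diameter at most $(3j+2)\ell$.
\begin{itemize}
\item Suppose $\sigma$ stays within distance $18\ell$ of $w$, and let $j\ge1$ be its number of red edges. Then $D(u,u')\le5\rho j\ell<\Gamma j\ell$, so $\sigma$ is not a geodesic.
\item Otherwise a subpath of $\sigma$ joins $w$ to some $z$ with $18\ell\le|z-w|\le19\ell$, and it has at least six red edges. Passing through big vertices near $w$ and $z$ costs at most $2\Gamma\ell+21\rho\ell<6\Gamma\ell$, again a contradiction.
\end{itemize}

Tile $\Zd$ with cubes of side $\lfloor\ell/d\rfloor$, and call a cube bad if one of its vertices is not good. At most two red edges of a geodesic start in a given cube, since any two points of the cube are joined by a single red edge. If $N_\ell$ is the number of bad cubes visited by the geodesic, then
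\begin{equation}\label{dyad}
D^{2\ell}(0^*,y^*)-D^\ell(0^*,y^*)\le2\Gamma\ell N_\ell .
\end{equation}

By~\eqref{finner}, there is $c_0>0$ such that, for large $\ell$, the number $N$ of bad cubes among $V$ given cubes satisfies $\E e^{c_0\ell N}\le\exp(Ve^{-dc_0\ell})$. Let $E$ be the event $\{|0^*|\le|y|,\ D^*(0,y)\le\rho|y|\}$, and let $s=\lceil\ell e^{c_0\ell}\rceil$. On $E$, the geodesic is covered by a connected family of $h=\lceil C(1+|y|/s)\rceil$ grid boxes of side $s$, one of which contains the origin. There are at most $C^h$ such families, and each meets at most $Che^{dc_0\ell}$ cubes. Markov's inequality gives
\[
\P\big(E,\ \ell N_\ell\ge C(1+|y|e^{-c_0\ell})+r\big)\le e^{-c_0r}.
\]
Now sum~\eqref{dyad} over $\ell=2^j\lfloor M/\Gamma\rfloor$. On $E$ we have $D^\ell(0^*,y^*)=D^*(0,y)$ once $\Gamma\ell>\rho|y|$, so only $C\log|y|$ terms matter. Since $\P(E^c)\le Ce^{-c|y|}$, the first assertion follows. Taking $r=\sqrt{|y|}$ and letting $|y|\to\infty$ gives $\mu_T\ge(1-Ce^{-cM})\mu$.
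\end{proof}

\subsection{Proof of Theorems~\ref{thD} and~\ref{thall}}

We first record two consequences of Theorem~\ref{thT}(i). Take $\delta=b^{-\chi}/C$. For $1\le b\le2n^6$ and $|x|\le b$ we obtain
\begin{equation}\label{lowb}
\P\big(\hT(0,x)\le\tfrac12m(x)-Cb^\chi-r\big)\le\exp\big(-r/(CM^2b^\chi)\big).
\end{equation}
Put $\Lambda_0=\log^7n$. By a union bound, the event
\[
\G=\big\{\hT(u,u')\ge\tfrac12m(u'-u)-\Lambda_0|u'-u|^\chi\ \text{ whenever }|u|,|u'|\le n^6\big\}
\]
has overwhelming probability.

\begin{proof}[Proof of Theorem~\ref{thD}]
Here $\chi=1/3$ and $m(y)\le C$. Since $D\ge T$, the bound~\eqref{lowD} follows from Theorem~\ref{thT}(i) with $\delta=c\sqrt{t/n}$ and $r=t/2$.

Next combine Theorem~\ref{thT}(iii), the bounds~\eqref{ends} and~\eqref{holes}, and Lemma~\ref{trunc} with $r=ct/\log n$. They show that $\P(D^*(0,y)\ge\mu(y)+t)$ is at most the right side of~\eqref{upD}. By~\eqref{holes}, the event $\{D(0,y)<\infty,\ D(0,y)\ne D^*(0,y)\}$ has probability at most $Ce^{-cn}$, and~\eqref{upD} follows. By~\eqref{ends}, the bound~\eqref{lowD} also holds for $D^*$. Integrating the two tails, and using~\eqref{AP} for very large deviations, gives~\eqref{varD}.

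With probability at least $1-1/n$, the event $\G$ holds, $D^*(0,y)-\mu(y)\lesssim n^{1/3}$ and $|0^*|+|y^*-y|\lesssim1$. Every vertex $z$ of a geodesic then satisfies $|z|\le Cn$ and $\hT(0^*,z)+\hT(z,y^*)\lesssim n^{1/3}$. Hence $m(z)+m(y-z)\lesssim n^{1/3}$. If $\K$ contains a ball of radius $\rho_0$ through $\theta$, comparing support functions gives
\[
m(w)\ge\rho_0\Big(\|w\|_2-\frac{w\cdot v}{\|v\|_2}\Big)\ge\frac{\rho_0\operatorname{dist}(w,\R_+v)^2}{2\|w\|_2}.
\]
Applying this to $z$ and to $y-z$ yields $\operatorname{dist}(z,[0,y])\lesssim n^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thall}]
The upper bound is obtained like~\eqref{upD}, with $v=y/n$ and $\chi=1/2$.

For the lower bound we may assume that $y_1>0$. Then $\theta_1\ge0$, by the reflection symmetry of $\mu$. Let $\ell=\lceil2t\rceil$ and $x=-\ell e_1$, and let $F$ be the set of edges incident to the vertices $-je_1$, $0\le j<\ell$. With probability at least $e^{-Ct}$, the open edges of $F$ are exactly those of the segment $[x,0]$.

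The following event is independent of the states of $F$: the points $x$ and $y$ are joined to infinity inside $\{z_1\le-\ell\}$ and $\{z_1\ge y_1\}$ respectively, and every open path from $x$ to $y$ avoiding $F$ has length at least $\mu(y)-t$. Its probability is at least $c$, because half-spaces percolate~\cite{GrM} and the last requirement holds on $\G$. When both events occur, uniqueness of the infinite cluster gives $\ell+\mu(y)-t\le D(0,y)<\infty$.
\end{proof}

\section{Moderate deviations: the lower tail}

Until Theorem~\ref{thkey} is proved, the weights are i.i.d.\ with an arbitrary law on $[1,M]$.

\begin{lemma}\label{coupling}
Let $x,y,k\in\Zd$ with $|k|=1$, and let $\alpha\in\R$. There is a coupling of two i.i.d.\ configurations $\omega,\omega'$, with passage times $T,T'$, such that for every $z\in\Zd$:
\begin{enumerate}[\rm(1)]
\item if $\alpha+T(x,z)+2M<T(y,z)$, then $T'(x+k,z+k)\le T(x,z)$;
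\item either $T'(y,z)\le T(y,z)$, or both $\alpha+T(x,z)$ and $\alpha+T'(x+k,z)$ are at most $T(y,z)+2M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We explore $\omega$ with two growths. The $y$-growth \emph{visits} each vertex $u$ at time $T(y,u)$. The $x$-growth tries $x$ at time $\alpha$. Whenever it \emph{accepts} a vertex $w$, at a time $a(w)$, it tries each neighbour $w'$ at time $a(w)+\omega(ww')$. Only the first trial at a vertex counts. A trial at $w$ is accepted if and only if the $y$-growth has not yet visited any vertex within distance $2$ of $w$. Simultaneous events are treated in a fixed order, visits first.

Since the weights are at least $1$, finitely many events occur before any given time. The next event is determined by the weights of the edges incident to the vertices already visited or accepted. At each visit or acceptance we read, one at a time, the unread edges at the vertex concerned, and we fill $\omega'$ as follows.
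\begin{itemize}
\item If $e$ is read at an acceptance, set $\omega'(e+k)=\omega(e)$.
\item If $e$ is read at a visit, set $\omega'(e)=\omega(e)$, unless $\omega'(e)$ is already defined.
\end{itemize}
In the first case the position $e+k$ is free. Indeed, its endpoints are within distance $2$ of the accepted vertex, so they have not been visited, and the $x$-growth can fill $e+k$ only from $e$. Each weight that we write is thus a fresh sample, placed at a free position chosen before the sample is read. We give independent weights to the positions that are never filled. Then $\omega'$ is i.i.d.\ with the same law as $\omega$.

All the edges at an accepted vertex $w$ are read by the $x$-growth. By induction,
\begin{equation}\label{acc}
\alpha+T(x,w)\le a(w)\qquad\text{and}\qquad\alpha+T'(x+k,w+k)\le a(w).
\end{equation}

Under the assumption of (1), every vertex $w$ of a geodesic from $x$ to $z$ satisfies $\alpha+T(x,w)+2M<T(y,w)$. So no vertex within distance $2$ of $w$ has been visited at time $\alpha+T(x,w)$. By induction along the geodesic, $w$ is accepted at exactly that time, and~\eqref{acc} gives (1).

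For (2), take a geodesic from $y$ to $z$ in $\omega$. If all its edges were copied by the $y$-growth, then $T'(y,z)\le T(y,z)$. Otherwise let $e=uu'$ be the last edge that was not, with $u$ before $u'$. When $u$ was visited, either $e$ had been read by the $x$-growth or the position $e$ had been filled by it. So some endpoint $w$ of $e$ or of $e-k$ was accepted with $a(w)\le T(y,u)$. Both $w$ and $w+k$ are within distance $2$ of $u'$, and the part of the geodesic after $u'$ has the same weights in $\omega$ and $\omega'$. Now~\eqref{acc} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thkey}(a)]
Let $\pm k\in S$ and $a\in\R$. Apply the lemma with $\alpha=a+\theta\cdot(x-y)$, and put
\[
A=X(x)+a,\quad B=X(y),\qquad A'=X'(x+k)+a-\eta,\quad B'=X'(y).
\]
We claim that
\begin{equation}\label{pathwise}
\min(A',B')\le\min(A,B)+5M\,\1_{\{|A-B|\le2M\}} .
\end{equation}
Suppose $A<B-2M$. Then (1) applies to a minimizer $z$ for $X(x)$, and using the target $z+k$ in $\omega'$ gives $A'\le A$. In the other cases, apply (2) to a minimizer $z$ for $X(y)$. Its first alternative gives $B'\le B$. Its second gives both $A\le B+2M$ and $A'\le B+2M+\theta\cdot k\le B+3M$. This proves~\eqref{pathwise}.

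Write $\Delta_x=X(y)-X(x)$, so that $|\Delta_x|\le2M|x-y|$. We can rewrite~\eqref{pathwise} as
\[
B'-B\le(B'-A')_+-(B-A)_++5M\,\1_{\{|A-B|\le2M\}}.
\]
The variables $B$ and $B'$ have the same law and $B'-B$ is bounded above. Truncation and Fatou's lemma therefore give $\E[B'-B]\ge0$. Hence, for every $a\in\R$,
\[
\E(\Delta_{x+k}+\eta-a)_+\ge\E(\Delta_x-a)_+-5M\,\P(|\Delta_x-a|\le2M).
\]
Multiply by $\lambda^2e^{\lambda a}$, with $\lambda>0$, and integrate over $a$:
\[
e^{\lambda\eta}\,\E e^{\lambda\Delta_{x+k}}\ge\big(1-10\lambda M\sinh(2\lambda M)\big)\,\E e^{\lambda\Delta_x}.
\]
For $\lambda M\le1/10$, the bracket is at least $\exp(-24\lambda^2M^2)$. Move $x$ to $y$ in $|x-y|$ steps. Since $\Delta_y=0$, we get
\[
\E e^{\lambda\Delta_x}\le\exp\big((\lambda\eta+24\lambda^2M^2)|x-y|\big).
\]
For $\lambda M>1/10$ this also holds, because $|\Delta_x|\le2M|x-y|$. Chernoff's bound gives~\eqref{gauss}.
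\end{proof}

To prove (b), we repeat a fast passage many times along a line. The origin then has a large advantage over distant starting points, and (a) bounds the probability of such an advantage.

\begin{proof}[Proof of Theorem~\ref{thkey}(b)]
The assumption means that
\begin{equation}\label{wedge}
\mu_T(x)\ge\theta\cdot x+|\zeta\cdot x|\quad\text{for all }x.
\end{equation}
In particular $\|\theta\|_\infty\le M$. Let $\delta=\|\zeta\|_\infty>0$. Choose the sign of $\zeta$ so that $\zeta\cdot y\ge0$, and choose a signed coordinate vector $\tau$ with $\zeta\cdot\tau=\delta$. Let $N$ be a large integer. In this proof the constants may depend on everything except $N$ and $\eps$.

Let $f$ be $0$ on the line $Ny+\Z\tau$ and $+\infty$ elsewhere. By~\eqref{wedge} and the shape theorem, the minima $X(x)$ are finite and attained, so (a) applies in the direction $\tau$ with $\eta=0$. Put $j=\lfloor Nt/\delta\rfloor$ and $u=-j\tau$.

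Let $q$ be the probability in~\eqref{chord}, and let $E$ be the event that $\hT(iy,(i+1)y)\le-t$ for all $0\le i<N$. By the Harris inequality, $\P(E)\ge q^N$. The event $E$ depends only on the edges inside the set $V$ of vertices within distance $M|y|$ of $\{0,y,\dots,Ny\}$. On $E$ we have $X(0)\le X(iy)-it$ for $0\le i\le N$. Since $X(Ny)\le0$ and $X$ is $2M$-Lipschitz, it follows that
\begin{equation}\label{tube}
X(0)\le-Nt\qquad\text{and}\qquad X(z)\ge X(0)-C\quad\text{for }z\in V.
\end{equation}

Fix $\eps\in(0,\delta)$. Let $H$ be the event that, for every $z$, every path from $u$ to $z$ using no edge inside $V$ has weight at least $\mu_T(z-u)-\eps(N+|z-u|)$. This event is independent of $E$, and $\P(H)\to1$ by the shape theorem. On $E\cap H$, consider an optimal path for $X(u)$.
\begin{itemize}
\item Suppose it avoids $V$, and let $z\in Ny+\Z\tau$ be its endpoint. We have $|z-u|\le CN+|\zeta\cdot(z-u)|/\delta$, so~\eqref{wedge} gives $X(u)\ge-C\eps N$.
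\item Suppose it first meets $V$ at $z$. Then $\zeta\cdot(z-u)\ge Nt-C$ and $|z-u|\le CN$, so $X(u)\ge Nt-C-C\eps N+X(z)$.
\end{itemize}
By~\eqref{tube}, in both cases $X(u)-X(0)\ge N(t-C\eps)$ for large $N$. For small $\eps$, the bound~\eqref{gauss} now gives
\[
\tfrac12q^N\le\exp\Big(-\frac{N\delta(t-C\eps)^2}{96M^2t}\Big).
\]
Let $N\to\infty$, then $\eps\to0$.
\end{proof}

We return to percolation, with $M=\lceil\log^2n\rceil$.

\begin{proof}[Proof of Theorem~\ref{thT}(i)]
There are a constant $C_0$ and a vector $\zeta$ with $\|\zeta\|_\infty=1$ such that
\[
\theta_\delta\pm\delta\zeta\in\K\quad\text{for }0<\delta\le1/C_0,\qquad\text{where }\theta_\delta=(1-C_0\delta^{1/\chi-1})\theta.
\]
For $\chi=1/2$, take $\zeta=e_1$ and $C_0=1$, since $\pm e_1\in\K$. For $\chi=1/3$, take $\zeta$ orthogonal to $v$; if $C_0$ is large, these points lie in the ball through $\theta$.

Choose $\theta_x\in\K$ with $\theta_x\cdot x=\mu(x)$, and put $\theta'=(1-n^{-10})(\theta_\delta+\theta_x)/2$. By convexity and Lemma~\ref{trunc}, $\theta'\pm\delta\zeta/4\in\K_T$. Moreover
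\[
\theta'\cdot x\ge\theta\cdot x+\tfrac12m(x)-C(\delta^{1/\chi-1}+n^{-10})|x|.
\]
It remains to apply~\eqref{chord} to $\theta'$.
\end{proof}

\begin{rem}\label{plane}
If $d=2$ and $p>\vec p_c$, the only normals at points of the percolation cone are $(\pm1,\pm1)$. Indeed, let $v$ be such a point in the first quadrant, and suppose that $(1,1)+2\zeta$ is a normal at $v$ with $\zeta\ne0$. Then $\zeta\cdot v=0$. Apply~\eqref{chord} to $(1-n^{-10})((1,1)+\zeta)$. With overwhelming probability, every $z$ with $|z|=n$ that is reached from $0$ by an oriented open path satisfies $\zeta\cdot z\lesssim1$. But $v$ lies in the closed asymptotic cone of oriented percolation, by~\cite{Mar} applied to the weights $\{1,2\}$. The central limit theorem for the edges of that cone~\cite{Kuc} gives, with probability bounded below, such a point with $\zeta\cdot z\ge c\sqrt n$. This is a contradiction.
\end{rem}

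\section{Asymptotic behaviour of the expectation}

We now prove Theorem~\ref{thT}(ii). For $\chi=1/2$ it follows from~\eqref{GMmean} and~\eqref{ends}. In the rest of this section, $\chi=1/3$ and $\mu(v)>|v|$.

Tile $\Zd$ with cubes of a fixed side $L_0$, and assign the edge $\{u,u+e_i\}$ to the cube containing $u$. We say that a path has a \emph{shortcut} in a cube $I$ if it has two vertices $u,u'\in I$ between which its weight exceeds $|u-u'|$. Opening all the edges of $I$ then saves at least one unit of time between $u$ and $u'$. Put $L=\lceil\log^7n\rceil$.

\begin{lemma}\label{short}
There are constants $\eta\in(0,1/8)$ and $L_0$ such that the following holds with overwhelming probability. Every self-avoiding path $\pi$ with $L$ edges that starts within distance $n^6$ of $0$ and satisfies $\hT(\pi)\le2\eta L$ has a shortcut.
\end{lemma}

\begin{proof}
Since $\K$ contains a ball through $\theta$, the function $m$ vanishes only on $\R_+v$. As $\mu(v)>|v|$, compactness gives $\eta\in(0,1/8)$ such that
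\[
\theta\cdot y>(1-8\eta)|y|\quad\Longrightarrow\quad\mu(y)\ge(1+\eta)|y|.
\]
Let $a(y)=\P(D(0,y)=|y|)$. By~\eqref{GMld}, $a(y)$ decays exponentially over the $y$ satisfying the left-hand inequality. For the other $y$ we have $\theta\cdot y-(1-4\eta)|y|\le-4\eta|y|$. Hence, for some $\beta>0$,
\[
Z=\sum_ya(y)\,e^{\beta(\theta\cdot y-(1-4\eta)|y|)}<\infty.
\]

A path without a shortcut meets each cube it visits in a single open monotone segment. A path with $L$ edges visits at most $J=2^d(L/L_0+1)$ cubes. So it consists of at most $J$ disjoint open monotone segments, with displacements $y_j$, joined by single edges. If $\hT(\pi)\le2\eta L$, then
\[
\sum_j\big(\theta\cdot y_j-(1-4\eta)|y_j|\big)\ge2\eta L-CJ.
\]
By the BK inequality, the probability that such a path starts at a given vertex is at most $J(2dZ)^Je^{-\beta(2\eta L-CJ)}$. For $L_0$ and $n$ large, this is at most $e^{-\beta\eta L}$. A union bound over the starting vertex concludes the proof.
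\end{proof}

\begin{lemma}\label{extra}
Fix $C_1$. Let $1\le b\le C_1n^2$, $|y|\le b$ and $r\ge b^\chi$. If $\P(\hT(0,y)\le r)\ge n^{-C_1}$, then $\E\hT(0,y)\lesssim r$.
\end{lemma}

\begin{proof}
Since $\hT(0,y)\le2Mb$, we may assume that $r\le b$. Let $\Q$ be the law $\P$ conditioned on $\{\hT(0,y)\le r\}$, and let $\omega'$ have law $\Q$. An event of overwhelming probability under $\P$ is also one under $\Q$.

\smallskip
\emph{A path with many shortcuts.} Let $X(u)=\min_z\{\hT(u,z)+\eta|z-y|\}$. Let $\G'$ be the intersection of $\G$, of the event in Lemma~\ref{short}, and of the two events
\begin{gather}
\hT(0,z)\ge-\tfrac\eta2|z|-\Lambda_0\quad\text{for all }z\in\Zd,\label{lin}\\
X(u)-X(u')\le\eta|u-u'|+10M\sqrt{|u-u'|}\,\log n\quad\text{for }|u|,|u'|\le n^6.\label{incr}
\end{gather}
The event~\eqref{lin} has overwhelming probability by Theorem~\ref{thT}(i), with $\delta$ a small constant. The same estimate shows that the minima $X(u)$ are almost surely attained. Then~\eqref{gauss} shows that~\eqref{incr}, and hence $\G'$, has overwhelming probability.

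Suppose that $\omega'\in\G'$. Let $z$ be a minimizer for $X(0)$ and let $\pi$ be a geodesic from $0$ to $z$. Then
\[
\hT(\pi)+\eta|z-y|=X(0)\le\hT(0,y)\le r.
\]
By~\eqref{lin}, both $|z|$ and the number of edges of $\pi$ are at most $b'=C(b+\Lambda_0)$. The event $\G$ then gives $|z-y|\lesssim r$.

The subpath of $\pi$ from $u$ to $u'$ has $\hT$-value $X(u)-X(u')$. By~\eqref{incr}, a subpath with $l\ge L$ edges therefore has $\hT$-value at most $2\eta l$. Its weight is at least $l$, so
\begin{equation}\label{ahead}
\theta\cdot(u'-u)\ge l/2.
\end{equation}
Cut $\pi$ into consecutive pieces $\pi_1,\pi_2,\dots$ of $L$ edges, followed by a shorter remainder. By Lemma~\ref{short}, each full piece $\pi_i$ has a shortcut in some cube $I_i$.

\smallskip
\emph{Back to the law $\P$.} Order the cubes meeting the ball of radius $n^6$ by the value of $\theta\cdot x$ at their centres $x$, breaking ties arbitrarily. The conditioning involves only these cubes, and the other edges keep their states in all that follows. Let $\Q_I$ be the conditional law of $\omega'_I$ given the earlier cubes. Let $\eps_I$ be its total variation distance to the product law $\P_I$. The chain rule for relative entropy and Pinsker's inequality give
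\begin{equation}\label{pinsker}
\E\sum_I\eps_I^2\le C_1\log n .
\end{equation}
Let $\Sigma$ be the sum of $\eps_I$ over the cubes to which some edge of $\pi$ is assigned, with $\Sigma=0$ off $\G'$.

Coupling $\P_I$ with $\Q_I$ optimally, cube after cube, produces a configuration $\omega$ of law $\P$ such that
\[
\P(\omega_I\ne\omega'_I\mid\omega')=\Big(1-\frac{\P_I(\omega'_I)}{\Q_I(\omega'_I)}\Big)_+\le C\eps_I.
\]
In $\omega$, follow $\pi$ and then go straight from $z$ to $y$. Each modified cube adds at most $CM$ to the weight of $\pi$, and the complement of $\G'$ contributes a negligible amount. Thus
\begin{equation}\label{back}
\E\hT(0,y)\lesssim r+\E\Sigma.
\end{equation}

\smallskip
\emph{Beyond the law $\Q$.} Let $q_I$ be the largest $\eps_{I'}$ over the cubes $I'$ that precede $I$ and lie within distance $4L$ of it, or $0$ if there is none. Given $\omega'$, open all the edges of $I$ with probability $q_I$, independently for each cube, and call the result $\omega''$. Given the earlier cubes of $\omega'$ and $\omega''$, the law of $\omega''_I$ is within total variation distance $\eps_I+q_I$ of $\P_I$. Its relative entropy is at most its chi-square distance, hence at most $C(\eps_I+q_I)^2$. By the chain rule, convexity and~\eqref{pinsker}, the relative entropy $\mathcal H$ of the law of $\omega''$ with respect to $\P$ satisfies
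\[
\mathcal H\le C\,\E\sum_I(\eps_I+q_I)^2\le CL^d\log n.
\]

Let $Y=\max_{|w|\le b'}(-\hT(0,w))\ge0$. By~\eqref{lowb}, $\E e^{\lambda Y}\le n^C$ under $\P$, with $\lambda=c/(M^2b'^{\chi})$. The entropy inequality gives
\[
\E Y(\omega'')\le(\mathcal H+C\log n)/\lambda\lesssim r.
\]
On $\G'$, the pieces $\pi_i$ are edge-disjoint, so the savings from their shortcuts add up. Hence $Y(\omega'')\ge\#\{i:I_i\text{ is opened}\}-r$, and
\[
\E\Big[\1_{\G'}\sum_iq_{I_i}\Big]\lesssim r.
\]
By~\eqref{ahead}, each cube used by $\pi_i$ precedes $I_{i+2}$, and it lies within distance $4L$ of $I_{i+2}$. Therefore $\Sigma\le L(3+\sum_iq_{I_i})$ and $\E\Sigma\lesssim r$. Together with~\eqref{back}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thT}(ii)]
Let $1\le|x|\le n^2$ and $N=\lceil n^3\rceil$. By~\eqref{GMmean} and~\eqref{ends}, with probability at least $1/2$ the event $\G$ holds and $\hT(0,Nx)\le N(m(x)+1)$. A geodesic from $0$ to $Nx$ then has at most $CN|x|\le n^6$ edges.

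View this geodesic as a curve carrying $2d+1$ measures: its weight, and the length travelled in each of the $2d$ lattice directions. Apply the Stromquist--Woodall theorem with $\alpha=1/N$, and round the endpoints of the intervals to vertices. We obtain at most $2d+1$ subpaths $\sigma_j$, with displacements $y_j$, such that
\[
\Big|\sum_jy_j-x\Big|\le C,\qquad\sum_j|y_j|\le C|x|,\qquad\sum_j\hT(\sigma_j)\le m(x)+CM.
\]
On $\G$, each $\hT(\sigma_j)$ is at least $-C\Lambda_0|x|^\chi$. Hence each is at most
\[
r=m(x)+C\Lambda_0|x|^\chi.
\]

There are at most $n^C$ choices for the endpoints of the $\sigma_j$. So there are deterministic vectors $y_j$, satisfying the first two bounds above, such that $\P(\hT(0,y_j)\le r)\ge n^{-C}$ for each $j$. Lemma~\ref{extra} and the triangle inequality give
\[
\E\hT(0,x)\le\sum_j\E\hT(0,y_j)+CM\lesssim r.
\]
Finally, $\E[\hT(0,x)_-]\lesssim|x|^\chi$ by~\eqref{lowb}.
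\end{proof}

\section{Moderate deviations: the upper tail}

It remains to prove Theorem~\ref{thT}(iii). We have no upper bound on the curvature, so we measure transverse displacements with $m$ itself. Write $\Rd=\R v\oplus\theta^\perp$, and put
\[
U(b,r)=\{u\in\theta^\perp:\ m(bv+u)+m(bv-u)\le r\},\qquad W_b=U(b,b^\chi).
\]
The function $m$ is subadditive and positively homogeneous, and $m(v)=0$. Hence $U(b,r)$ is a symmetric convex body in $\theta^\perp$ that increases with $b$ and $r$. It contains the ball of radius $cr$ and is contained in the ball of radius $C(b+r)$. Moreover $U(\lambda b,\lambda r)=\lambda U(b,r)$, and $U(b,\lambda r)\subset\lambda U(b,r)$ for $\lambda\ge1$. In particular, for $R\ge1$,
\begin{equation}\label{nest}
R^{-1}W_b\subset W_{b/R}\subset R^{-\chi}W_b.
\end{equation}

For $1/2\le b\le n$, a \emph{$b$-block} is a segment from a point $a\in\Rd$ to a point $a+x$, with $x\in bv+W_b$. Its \emph{tube} is
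\[
a+[-C_1b,C_1b]\,v+\Lambda_1W_b,
\]
where $C_1$ and $\Lambda_1$ are chosen below. Its \emph{cost} $\xi$ is the positive part of the smallest value of $\hT(\pi)$ over the paths $\pi$ from $[a]$ to $[a+x]$ inside the tube.

\begin{lemma}\label{block}
There are a constant $C_1$ and numbers $\Lambda_1,\Lambda_2\lesssim1$ such that every $b$-block satisfies $\E e^{\lambda_b\xi}\le4$, where $\lambda_b=1/(\Lambda_2b^\chi)$.
\end{lemma}

\begin{proof}
By translation we may assume that $|a|\le d$. Let $\eps>0$ be a constant, to be fixed later. By Theorem~\ref{thT}(ii) and Markov's inequality, there is $\Lambda$ with $\Lambda_0\le\Lambda\lesssim1$ such that the event
\[
E=\G\cap\{\hT([a],[a+x])\le\Lambda b^\chi\}
\]
has probability at least $1-\eps$.

Suppose that $b>\Lambda^2$, so that $\Lambda b^\chi\le b$. On $E$, a geodesic from $[a]$ to $[a+x]$ has at most $Cb$ edges. If $a+z$ is one of its vertices, then $\G$ gives $m(z)+m(x-z)\le C\Lambda b^\chi$. Write $z=sv+u'$ and $x=bv+u$, with $u,u'\in\theta^\perp$. Then $|s|\le C_1b$, for a large constant $C_1$ that does not depend on $\eps$. Since $m(bv-u)\le b^\chi$, subadditivity gives
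\[
m(sv+u')+m((2b-s)v-u')\le C\Lambda b^\chi.
\]
Thus $u'\in U((C_1+2)b,C\Lambda b^\chi)\subset\Lambda_1W_b$, where $\Lambda_1$ is a large multiple of $\Lambda$. So on $E$ the geodesic lies in the tube, and $\xi\le\Lambda b^\chi$.

Choose an integer $R$ with $R^\chi\ge2(2C_1+1)$, and then $\eps=4^{-R}$. A lattice path that follows the segment lies in the tube, so $\xi\le CMb$ always. Taking $\Lambda_2=CM\Lambda^2$ settles the case $b\le\Lambda^2$.

For larger $b$ we argue by induction. Cut the block into $R$ equal parts. By~\eqref{nest}, these are $(b/R)$-blocks whose tubes lie in the original tube. Their costs therefore satisfy $\xi\le\sum_j\xi_j$. Each edge lies in at most $2C_1+1$ of the small tubes, and $2(2C_1+1)\lambda_b\le\lambda_{b/R}$. So~\eqref{finner} and the induction hypothesis give $\E\exp(2\lambda_b\sum_j\xi_j)\le4^R$. By the Cauchy--Schwarz inequality,
\[
\E e^{\lambda_b\xi}\le e+\P(E^c)^{1/2}\,2^R\le4.\qedhere
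\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thT}(iii)]
Let $n^\chi\le r\le n/4$. We build a random polygonal line, independent of the percolation. Let $s_k=2^{-k}n$, and let $k_0$ be the last index with $s_{k_0}\ge r$. For $1\le k\le k_0$, let the $u_k$ be independent and uniform on $\frac14U(s_k,r)$. The vertices of the line are the points $s_kv+u_k$ and $(n-s_k)v+u_k$, ordered by their component along $v$. Its two ends are within distance $Cr$ of $0$ and of $nv$.

Consider one of its segments, and let $s\in[r,n]$ be its length along $v$. Since $U(2s,r)\subset2U(s,r)$, its displacement lies in $sv+U(s,r)$. Put
\[
J=\big\lceil(r/s^\chi)^{1/(1-\chi)}\big\rceil,\qquad b=s/J.
\]
Then $b\ge1/2$ and $r\le Jb^\chi\le2r$, so that
\[
J^{-1}U(s,r)\subset W_b\subset2J^{-1}U(s,r).
\]
The segment thus splits into $J$ consecutive $b$-blocks. Let $Y$ be the sum of their costs, averaged over the $u_k$.

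The transverse position of the start of a block is a convex combination of two independent variables $u_k,u_{k+1}$. One of the two coefficients is at least $1/2$, so this position has density at most $1/\operatorname{vol}(\frac18U(s,r))$. It falls in a given translate of $\Lambda_1W_b$ with probability at most $(16\Lambda_1/J)^{d-1}$. The mean number of blocks whose tube contains a given edge is therefore at most
\[
\varrho=(2C_1+1)(16\Lambda_1/J)^{d-1}.
\]

Now $Y$ is a finite linear combination of block costs, whose coefficients sum to $J$. Apply~\eqref{finner} with these coefficients divided by $\varrho$. Lemma~\ref{block} gives $\E e^{\lambda_bY/\varrho}\le4^{J/\varrho}$. Since $J/\lambda_b\le2\Lambda_2r$, it follows that
\[
\P(Y\ge6\Lambda_2r)\le e^{-J/\varrho}\le\exp\Big(-c\,\Lambda_1^{1-d}(r/n^\chi)^{d/(1-\chi)}\Big).
\]

For every value of the $u_k$, $\hT(0,[nv])$ is at most $CMr$ plus the total cost of all the blocks. After averaging, it is at most $CMr$ plus the sum of the variables $Y$ of the segments, of which there are at most $C\log n$. Choosing $r=t/(C\Lambda_2\log n)$ and taking a union bound over the segments completes the proof.
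\end{proof}

\end{document}
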